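\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\bydef}{\overset{def}{=}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}

\begin{document}

\title{Non-existence and controllability in the critical space $H^{0,\frac12}$ for the 3-D Navier-Stokes and Navier-Stokes-Boussinesq Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
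\maketitle

\begin{abstract}
\noindent Solutions of the 3-D Navier-Stokes equations are unique in the energy space built on the critical anisotropic Sobolev space $H^{0,\frac12}$. Their existence has remained open, even with full viscosity. We prove that it fails for a dense $G_\delta$ set of initial velocities, with or without vertical viscosity and with or without Boussinesq coupling. This follows from a controllability property of the unforced Navier-Stokes equations. Any smooth flow can be brought arbitrarily close to any other one, in an arbitrarily short time, by a perturbation of its initial datum which is arbitrarily small in $\dot H^{0,\frac12}$. In particular, the data with global smooth solutions are dense, for this scale-invariant norm, among smooth data of any size.
\end{abstract}

\noindent{\it keywords:} Navier-Stokes equations, Boussinesq system, Horizontal dissipation, Critical spaces, Non-existence, Large global solutions.

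\tableofcontents

\section{Introduction and main results}

In models of the ocean and of the atmosphere, the vertical diffusion is usually much weaker than the horizontal one and is often neglected. To treat both situations together, we fix $\nu\geq0$, put $\Delta_\nu\bydef\Delta_h+\nu\partial_3^2$ with $\Delta_h\bydef\partial_1^2+\partial_2^2$, and study
\begin{equation}\label{NSB}
\left\{\begin{array}{l}
(\partial_t+u\cdot\nabla)u-\Delta_\nu u+\nabla P=\rho e_3\quad\text{in }\R_+\times\R^3,\\
(\partial_t+u\cdot\nabla)\rho-\Delta_\nu\rho=0,\\
\div u=0,\qquad (u,\rho)_{|t=0}=(u_0,\rho_0).
\end{array}\right.\tag{$NSB_\nu$}
\end{equation}
Here $u$ is the velocity, $\rho$ the density and $P$ the pressure. For $\rho=0$ we obtain
\begin{equation}\label{NS}
(\partial_t+u\cdot\nabla)u-\Delta_\nu u+\nabla P=0,\qquad\div u=0,\qquad u_{|t=0}=u_0,\tag{$NS_\nu$}
\end{equation}
which is the classical Navier-Stokes system when $\nu=1$.

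A \emph{weak solution} of \eqref{NSB} on $[0,T]$ will be a distributional solution such that $u$ is weakly continuous in $L^2$, $\nabla_hu\in L^2_TL^2$ and $\rho\in L^\infty_TL^2$. We call it a \emph{Leray solution} if, with $\nabla_\nu\bydef(\nabla_h,\sqrt\nu\,\partial_3)$,
\begin{equation}\label{energy}
\norm{u(t)}_{L^2}^2+2\int_0^t\norm{\nabla_\nu u}_{L^2}^2\leq\norm{u_0}_{L^2}^2+2\int_0^t\!\!\int\rho u^3\qquad\text{for all }t\in[0,T].
\end{equation}

The system \eqref{NS} is invariant under $u\mapsto u_\ell\bydef\ell u(\ell^2t,\ell x)$. For dyadic $\ell$, so are the norms
$$[f]_q\bydef\Big(\sum_{j\in\Z}2^{jq/2}\|\dot\Delta_j^vf\|_{L^2}^q\Big)^{1/q},$$
where $\dot\Delta_j^v$ localizes to $|\xi_3|\sim2^j$. Let $\cB_q$ be the space with norm $\norm f_{L^2}+[f]_q$. Thus $[\,\cdot\,]_2$ is the $\dot H^{0,\frac12}$ norm, and $\cB_2=H^{0,\frac12}$, where $H^{0,s}\bydef L^2(\R^2_h;H^s(\R_v))$.

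\medskip
Let us recall what is known in these spaces. For $\nu>0$, Iftimie \cite{If1} solved \eqref{NS} in critical anisotropic Sobolev spaces with less than half a vertical derivative. At the endpoint he had to replace the $\ell^2$ sum by an $\ell^1$ sum. For $\nu=0$, existence in $H^{0,s}$, $s>\frac12$, is due to Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}, and uniqueness to Iftimie \cite{If2}. Paicu \cite{Pa} constructed local solutions when $[u_0]_1$ is finite and global ones when it is small. Burq, Liu and Zhang \cite{BLZ} proved that they depend continuously on the data. Paicu also proved uniqueness in the class
\begin{equation}\label{class}
u\in L^\infty_TH^{0,\frac12},\qquad\nabla_hu\in L^2_TH^{0,\frac12}.
\end{equation}
Dreyfuss and Houamed \cite{DH} extended these uniqueness results to $(NSB_0)$ and constructed solutions for $s>\frac12$. They point out that existence for $s=\frac12$ is unknown, including for $(NS_1)$.

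The closest negative result is due to Feng, Wang and Wu \cite{FWW}, who prove norm inflation for $(NS_0)$ in the isotropic space $H^{\frac12}$. That statement is false for $\nu>0$, by the theorem of Fujita and Kato \cite{FK}.

\medskip
Our first result settles the existence problem for every $\nu\geq0$. We write $H^\infty_\sigma$ for the divergence free fields of $\bigcap_mH^m(\R^3)$, and $\cV$ for those with compact support. For $W\in H^\infty_\sigma$, the smooth solution of \eqref{NS} with datum $W$ is $S(t)W$, and its lifespan is $T^*(W)$.

\begin{theo}[\textbf{Non-existence}]\label{th1}
Let $\nu\geq0$ and $1<q\leq2$. The space of divergence free fields of $\cB_q$ contains a dense $G_\delta$ set $\mathcal G$ such that the following holds for all $u_0\in\mathcal G$, $\rho_0\in L^2$ and $T>0$.
\begin{enumerate}
\item[(i)] No weak solution of \eqref{NSB} on $[0,T]$ satisfies either one of the two conditions in \eqref{class}.
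\item[(ii)] Let $(u,\rho)$ be any Leray solution on $[0,T]$. For every $W\in H^\infty_\sigma$ and $0<T'<T^*(W)$, there are $t_i\to0$ and dyadic numbers $\ell_i\to0$ such that
$$\ell_i\,u(t_i+\ell_i^2t,\ell_ix)\longrightarrow (S(t)W)(x)\quad\text{in }L^\infty(0,T';L^2_{loc}).$$
\end{enumerate}
\end{theo}

The theorem applies to \eqref{NS} by taking $\rho=0$, and $\mathcal G$ contains arbitrarily small data. Hence the exponent $q=1$ in \cite{If1,Pa} is optimal. For $\nu>0$ Leray solutions exist, and (ii) says that each of them contains small copies of every smooth Navier-Stokes flow. By Fatou's lemma, they are unbounded in $L^3$ near $t=0$ and satisfy no critical Serrin condition there.

Theorem \ref{th1} comes from the following result on smooth solutions.

\begin{theo}[\textbf{Control by the initial datum}]\label{th2}
Let $\nu\geq0$, $1<q\leq2$, $m\in\mathbb N$ and $\eps>0$. Let $a,W\in H^\infty_\sigma$ be arbitrary and let $0\leq T<T^*(W)$. There exist $b\in\cV$ and $t_0\in(0,\eps)$ such that
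$$[b]_q+\|b^h\|_{\cB_1}<\eps,$$
the solution $u(t)=S(t)(a+b)$ of the unforced system \eqref{NS} is smooth on $[0,t_0+T]$, and
$$\sup_{0\leq t\leq T}\Big(\norm{u(t_0+t)-S(t)W}_{C^m}+\big[u(t_0+t)-S(t)W\big]_1\Big)<\eps .$$
If $W=0$, the same holds on the whole half-line $t\geq0$.
\end{theo}

\begin{cor}[\textbf{Large data}]\label{cor}
Let $\nu\geq0$.
\begin{enumerate}
\item[(i)] The data which generate a global smooth solution of \eqref{NS} are dense in $\cV$, and in $H^\infty_\sigma$, for the $\dot H^{0,\frac12}$ norm.
\item[(ii)] Suppose that all $u_0\in\cV$ which are small enough in $H^{0,\frac12}$ generate global smooth solutions. Then the data with global smooth solutions are dense in $H^\infty_\sigma$ for each of the norms $\norm\cdot_{C^m}+[\,\cdot\,]_1$.
\end{enumerate}
\end{cor}

By (ii), a small data regularity theorem in $H^{0,\frac12}$, even without any estimate, would exclude every singularity that is stable in these norms, whatever the size of the data. Theorem \ref{th2} should also be compared with \cite{PZ,LPZ}. There, global solutions are obtained when $u_0^h$ or $\partial_3u_0$ is small relative to the size of the whole datum. Taking $a=0$, we see that the smallness of $\|u_0^h\|_{\cB_1}+[u_0]_2$ alone does not restrict the later motion.

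These results do not decide whether all smooth solutions of the unforced equations are global. The perturbation $b$ has a very large energy, so that Corollary \ref{cor}(i) concerns the homogeneous norm only. Theorem \ref{th2} and Corollary \ref{cor} are proved for $\rho=0$.

\medskip
The proof has three ingredients.
\begin{itemize}
\item If $B(t,x_h)$ solves the heat equation, the system of vertical jets $Be_3$ solves \eqref{NS}, whatever its amplitude. A point has zero capacity in $H^{\frac12}(\R)$, so these jets can be cut off in $x_3$ at an arbitrarily small cost in $\dot H^{0,\frac12}$. Slowly varying flows were studied by Chemin and Gallagher \cite{CG}. A logarithmic vertical profile is also used in \cite{FWW}, together with a scalar shear and an analytic stability estimate.
\item The main step is to let a small horizontal flow stir jets of frequency $\lambda$ and amplitude of order $\lambda^{3/2}$. This is the lift-up effect \cite{EP}. It makes the decay of the jets depend on $x_3$, and their momentum flux then leaves behind a prescribed field $\PP(fe_3)$, where $\PP$ is the Leray projector. The usual stability estimate loses a factor $\exp(C\sqrt\lambda)$ here. We avoid this loss with an expansion to high order, in the spirit of \cite{Gr}, and with analyticity in $x_3$, as in \cite{CGP}.
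\item Oscillating fields $\PP(fe_3)$ generate all the others. This is the transfer from high to low frequencies of Bourgain and Pavlovi\'c \cite{BP}, combined with a decomposition into rank-one stresses as in Coiculescu and Palasek \cite{CP} and Palasek \cite{Pal}. In \cite{Pal}, a prescribed shear flow is approximately reached from data which are bounded, but not small, in $BMO^{-1}(\mathbb T^3)$, and an extension to other targets is suggested. We add the stresses one at a time, as in the control theory of Agrachev and Sarychev \cite{AS}.
\end{itemize}

Section 2 contains the notations and four lemmas. The two oscillatory constructions are carried out in section 3, and the results above are proved in section 4. In the Appendix we show that smallness in $H^{0,\frac12}$ does not prevent blow-up when a small smooth force is allowed.

\section{Functional framework}

\subsection{Notations and functional spaces}

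We write $x=(x_h,x_3)$ and $u=(u^h,u^3)$. The $C^m$ norm is the supremum over $\R^3$ of the derivatives of order at most $m$. We denote by $\cE$ the space of real $L^2$ functions with compactly supported Fourier transform, and by $\cE_\sigma$ the divergence free fields with components in $\cE$. Both $\cE_\sigma$ and $\cV$ are dense in $H^m_\sigma$. The symbol of $\PP$ is $\PP(\xi)=I-\xi\otimes\xi/|\xi|^2$.

We refer to \cite{BCD} for the Littlewood-Paley theory, of which we need only
\begin{equation}\label{basic}
[f]_q\leq[f]_1\lesssim\norm f_{L^2}^{\frac12}\norm{\partial_3f}_{L^2}^{\frac12},\qquad
[f]_2^2\approx\int_{\R}\int_{\R^3}\frac{|f(x+ze_3)-f(x)|^2}{z^2}\,dx\,dz .
\end{equation}
The classical energy method gives, for every $\nu\geq0$, a unique solution $S(t)W\in H^\infty_\sigma$, which can be continued as long as its $H^3$ norm is bounded. The \emph{residual} of a field $v$ is
$$\cR(v)\bydef\partial_tv-\Delta_\nu v+\PP\div(v\otimes v).$$

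\subsection{Auxiliary Lemmata}

\begin{lemma}\label{stab}
Let $I=[0,T]$ or $I=\R_+$, and let $v\in C^1(I;H^\infty_\sigma)$.
\begin{enumerate}
\item[(a)] For $m\geq3$ there are $c_m,C_m>0$ such that, if $u_0\in H^\infty_\sigma$ and
$$\eta\bydef\Big(\norm{u_0-v(0)}_{H^m}+\norm{\cR(v)}_{L^1(I;H^m)}\Big)\exp\Big(C_m\int_I\norm{\nabla v}_{C^m}\Big)\leq c_m,$$
then $S(t)u_0$ exists on $I$ and $\norm{S(t)u_0-v(t)}_{H^m}\leq\eta$ there.
\item[(b)] Every Leray solution of \eqref{NSB} on $I=[0,T]$ satisfies
$$\sup_I\norm{u-v}_{L^2}\leq\Big(\norm{u_0-v(0)}_{L^2}+\norm{\cR(v)}_{L^1_TL^2}+\norm\rho_{L^1_TL^2}\Big)\exp\Big(C\int_I\norm{\nabla v}_{L^\infty}\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=u-v$. In case (a), $\langle r\cdot\nabla r,r\rangle_{H^m}$ is a sum of terms
$$\int\partial^\alpha r^j\;\partial_j\partial^{\alpha'-\alpha}r\cdot\partial^{\alpha'}r,\qquad0\neq\alpha\leq\alpha',\quad|\alpha'|\leq m.$$
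One factor is a derivative of $\nabla_hr$ of order at most $m-1$. It is the second one if $j\leq2$, and the first one if $j=3$, since $\partial_3r^3=-\div_hr^h$. We estimate this factor in $L^\infty_vL^2_h$ and the other two in $L^2_vL^4_h$. By the inequalities of Sobolev and Ladyzhenskaya,
$$\frac12\frac d{dt}\norm r_{H^m}^2+\norm{\nabla_hr}_{H^m}^2\leq C\norm r_{H^m}\norm{\nabla_hr}_{H^m}^2+C\norm{\nabla v}_{C^m}\norm r_{H^m}^2+\norm{\cR(v)}_{H^m}\norm r_{H^m}.$$
The cubic term is absorbed while $\norm r_{H^m}\leq1/C$. Gronwall's lemma and a continuity argument give (a).

In case (b), we use $v$ as a test function and combine the result with \eqref{energy} and with the energy identity for $v$. This gives
$$\norm{r(t)}_{L^2}^2\leq\norm{r(0)}_{L^2}^2-2\int_0^t\!\!\int(r\cdot\nabla v)\cdot r+2\int_0^t\!\!\int(\rho e_3-\cR(v))\cdot r,$$
and Gronwall's lemma applies again.
\end{proof}

The next lemma is a variant of the $L^4$ criterion of J.-L. Lions. See \cite{YWW} for the energy equality when $\nu=0$.

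\begin{lemma}\label{ee}
A weak solution which satisfies one of the conditions in \eqref{class} is a Leray solution.
\end{lemma}

\begin{proof}
We have $u\in L^4_TL^4$, because
$$\norm u_{L^4}^2\lesssim\big\||D_h|^{\frac12}|D_3|^{\frac14}u\big\|_{L^2}^2\lesssim\min\big(\norm{\nabla_hu}_{L^2}[u]_2,\ \norm u_{L^2}[\nabla_hu]_2\big).$$
Also $u^3\in L^2_TH^1$, since $\div u=0$. Let $J$ be a standard mollifier in $x$. We apply $J$ to the equation for $u$, multiply by $Ju$, integrate over $[0,t]\times\R^3$ and let $J\to I$. The horizontal part of the nonlinear term is
$$-\sum_{j\leq2}\iint J(u^ju)\cdot\partial_jJu\longrightarrow-\sum_{j\leq2}\iint u^ju\cdot\partial_ju=\frac12\iint|u|^2\div_hu^h.$$
By the commutator lemma of Friedrichs and DiPerna-Lions \cite{DL}, the conditions $u^3\in L^2_TH^1$ and $u\in L^4_TL^4$ imply that $J\partial_3(u^3u)-\partial_3(u^3Ju)\to0$ in $L^{4/3}_TL^{4/3}$. The vertical part therefore has the same limit as $\frac12\iint|Ju|^2\partial_3u^3$, namely $\frac12\iint|u|^2\partial_3u^3$. The two limits cancel. It follows that $\nabla_\nu u\in L^2_TL^2$ and that \eqref{energy} holds with equality.
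\end{proof}

\begin{lemma}\label{cut}
There are $\chi_n\in C_c^\infty(\R;[0,1])$, equal to $1$ on $[-2^n,2^n]$, such that $\chi_n'\to0$ in every $H^k(\R)$ and
$$[\chi_n(x_3)f(x_h)]_q\leq Cn^{\frac1q-1}\norm f_{L^2(\R^2)}\qquad\text{for all }q\geq1.$$
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-1,1]$, and $\chi_n=\frac1n\sum_{l=n+1}^{2n}\chi(2^{-l}\cdot)$. Then $\norm{\chi_n'}_{H^k}\lesssim2^{-n/2}$. The sequence $c_j=2^{j/2}\|\dot\Delta_j\chi\|_{L^2}$ is summable, and $2^{j/2}\|\dot\Delta_j\chi_n\|_{L^2}\leq\frac1n\sum_{l=n+1}^{2n}c_{j+l}$. Young's inequality gives the bound.
\end{proof}

We call \emph{elementary} a field of the form
\begin{equation}\label{elem}
Z=-\PP\div(\alpha^2\zeta\otimes\zeta),\qquad\alpha\in\cE,\quad\zeta\in\R^3,\quad|\zeta|=1,\quad\zeta^3\neq0.
\end{equation}
Such a field belongs to $\cE_\sigma$.

\begin{lemma}\label{cone}
For $m\geq3$, finite sums of elementary fields are dense in $H^m_\sigma$.
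\end{lemma}

\begin{proof}
These sums form a convex cone. If it is not dense, the Hahn-Banach theorem gives a nonzero divergence free $\Phi\in H^{-m}$ with $\langle\Phi,Z\rangle\leq0$ for every elementary $Z$. By continuity in $\zeta$, the symmetric matrix $\langle\partial_i\Phi^j+\partial_j\Phi^i,\alpha^2\rangle$ is then nonpositive for each $\alpha\in\cE$. Its trace is zero, so it vanishes. By polarization, the same is true with $\alpha\alpha'$ in place of $\alpha^2$. These products are dense in $H^{m+1}$, as one sees by taking $\alpha'=\alpha_0(\cdot/L)$ with $\alpha_0(0)=1$ and $L\to\infty$. Thus $\partial_i\Phi^j+\partial_j\Phi^i=0$. It follows that $\Delta\Phi=0$, so $\Phi=0$, a contradiction.
\end{proof}

\section{Oscillating solutions and a priori estimates}

In this section $\lambda$ is a large parameter, and constants may depend on everything except $\lambda$ and the time. We use the fast variables $s=\lambda^2t$, $y=\lambda x$, and we work up to the time
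$$s_\lambda\bydef(\log\lambda)^2,\qquad t_\lambda\bydef\lambda^{-2}s_\lambda .$$

\subsection{Two-scale expansions}

Let $\Lambda$ be either $\Z^2\times\{0\}$, or $\Z k_0$ with $k_0\in\R^3$ and $|k_0^h|=1$. A \emph{profile} is a real-valued finite sum
$$U(s,x,y)=\sum_{k\in\Lambda}U^{(k)}(s,x)e^{ik\cdot y},$$
whose coefficients $U^{(k)}\in C^\infty(\R_+;L^2)$ have their spectra in a fixed ball and satisfy
$$\|U^{(0)}(s)\|_{L^2}+e^s\sum_{k\neq0}\|U^{(k)}(s)\|_{L^2}\leq C(1+s)^C.$$
We write $\overline U=U^{(0)}$, $U^*=U-\overline U$ and $U^\sharp(t,x)=U(\lambda^2t,x,\lambda x)$. Note that
\begin{equation}\label{dead}
\|(U^*)^\sharp(t_\lambda)\|_{H^m}=O(\lambda^{-N})\qquad\text{for all }m,N.
\end{equation}
By Bernstein's inequality, products and $(x,y)$-derivatives of profiles are profiles. Let $L_0$ be the operator $\Delta_\nu$ in the variable $y$. Since $|k^h|\geq1$ on $\Lambda\setminus\{0\}$, the solution of $(\partial_s-L_0)U=F$ is a profile whenever $F$ is a profile and $U(0)$ is the initial value of a profile.

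For a symmetric tensor $M$, the symbol of $\PP\div$ is $\kappa(\xi)M=i\PP(\xi)M\xi$. It is homogeneous of degree one. On the $k$-th coefficient of a profile, $\lambda^{-1}\PP\div$ acts as the multiplier $\kappa(k+\xi/\lambda)$. For $k=0$ this equals $\lambda^{-1}\kappa(\xi)$. For $k\neq0$ we expand it by Taylor's formula. This defines operators $Q_j$ on profiles such that, for every $J$,
$$\Big\|\lambda^{-1}\PP\div M^\sharp-\sum_{j<J}\lambda^{-j}(Q_jM)^\sharp\Big\|_{L^2}\leq C\lambda^{-J}(1+s)^C,\qquad\overline{Q_0M}=0,\qquad\overline{Q_1M}=\PP\div\overline M.$$
The equation $\lambda^{-2}\cR(U^\sharp)=0$ thus has the formal expansion
\begin{equation}\label{formal}
(\partial_s-L_0-\lambda^{-1}L_1-\lambda^{-2}L_2)U+\sum_{j\geq0}\lambda^{-1-j}Q_j(U\otimes U)=0,
\end{equation}
where $L_1=2\nabla_{\nu,x}\cdot\nabla_{\nu,y}$ and $L_2$ is $\Delta_\nu$ in the variable $x$.

We will solve \eqref{formal} by series in decreasing powers of $\lambda^{1/2}$ whose coefficients are profiles. The residual of a truncated series is a finite sum of Taylor remainders and of terms of high order. On $[0,t_\lambda]$ each of them is $O(\lambda^{-p}s_\lambda^C)$ in $L^2$, where $p\to\infty$ with the order of truncation, and its spectrum lies in $\{|\xi|\leq C\lambda\}$. Hence, given $m$ and $N$, a truncation of sufficiently high order has a residual $E$ with
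\begin{equation}\label{res}
\sup_{[0,t_\lambda]}\norm E_{H^m}\leq C\lambda^{-N}.
\end{equation}

\subsection{Amplification by vertical jets}

The function
$$g(s,y)\bydef e^{-s}\cos y_1+e^{-2s}\sin(y_1+y_2)$$
solves the heat equation. Fix $K\geq1$, $\beta\in\cE$, and a real function $\phi(x_h)$ with $\widehat\phi\in C_c^\infty(\R^2)$. We define the jets and the small stirring field by
\begin{equation}\label{Bd}
B(t)\bydef K\lambda^{\frac32}e^{t\Delta_h}\big(\phi(x_h)g(0,\lambda x)\big),\qquad
d\bydef K^{-2}\lambda^{-1}(\partial_2,-\partial_1,0)\big(\beta\sin\lambda x_2\big).
\end{equation}
The field $Be_3+r$ solves \eqref{NS} if $r$ is divergence free and
\begin{equation}\label{eqr}
\partial_tr-\Delta_\nu r+\PP\div\big(B(r\otimes e_3+e_3\otimes r)+r\otimes r\big)=0.
\end{equation}

\begin{prop}\label{jets}
Let $a\in\cE_\sigma$ and $m\geq3$. For large $\lambda$, equation \eqref{eqr} has a solution $r\in C^1([0,t_\lambda];H^\infty_\sigma)$ with $r(0)=a+d$. Moreover,
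$$r(t_\lambda)\longrightarrow a+\frac1{32}\PP\big(\phi^2\partial_3\beta\,e_3\big)\quad\text{in }H^m\text{ as }\lambda\to\infty.$$
\end{prop}

The limit does not depend on $K$, while $d$ has size $K^{-2}$.

\begin{proof}
\noindent$\bullet$~\textbf{The profile equations.}
We take $\Lambda=\Z^2\times\{0\}$. The heat flow multiplies the Fourier transform of the coefficient of $e^{ik\cdot y}$ by $e^{-s|k|^2}\exp(-2s\lambda^{-1}k\cdot\xi-s\lambda^{-2}|\xi|^2)$. Expanding the last factor, we get
$$B=K\lambda^{\frac32}G^\sharp,\qquad G\sim\phi g+\sum_{j\geq1}\lambda^{-j}G_j.$$
Each $G_j$ is a finite sum of products of $e^{-s|k|^2}e^{ik\cdot y}$ with $k\neq0$, of a polynomial in $s$, and of a derivative of $\phi$. Multiplication by $\phi g$ or by $G_j$ therefore preserves profiles. For $s\leq s_\lambda$, the remainder after $J$ terms is $O(\lambda^{-J}s_\lambda^J)$ in $L^\infty$. So \eqref{res} applies to equation \eqref{eqr} as well.

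We look for $r=(v,\lambda^{\frac12}w)^\sharp$, with $v\sim\sum_{p\geq0}\lambda^{-p/2}v_p$ horizontal and $w\sim\sum_{p\geq0}\lambda^{-p/2}w_p$ scalar. The tensor in \eqref{eqr} is
$$\big(2K\lambda^2Gw+\lambda w^2\big)e_3\otimes e_3+\big(K\lambda^{\frac32}G+\lambda^{\frac12}w\big)(v\otimes e_3+e_3\otimes v)+v\otimes v.$$
For $k\in\Lambda\setminus\{0\}$ we have $k\cdot e_3=0$ and $\PP(k)e_3=e_3$. Hence
\begin{gather*}
Q_0(f\,e_3\otimes e_3)=0,\qquad Q_1(f\,e_3\otimes e_3)=\partial_3f^*e_3+\PP(\partial_3\overline f\,e_3),\\
Q_0(v\otimes e_3+e_3\otimes v)=(\div_yv)e_3,
\end{gather*}
where $\partial_3$ is the derivative in $x_3$. The nonlinear term of \eqref{formal} is thus
$$\lambda^{\frac12}K\phi\div_y(gv)\,e_3+2KQ_1(\phi gw\,e_3\otimes e_3)+O(\lambda^{-\frac12}).$$
We divide the vertical equation by $\lambda^{\frac12}$ and collect the coefficients of $\lambda^{-p/2}$:
\begin{align}
(\partial_s-\Delta_y)v_p+2K\big(\PP(\phi\,\partial_3\overline{gw_p}\,e_3)\big)^h&=F_p,\label{vp}\\
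(\partial_s-\Delta_y)w_p+K\phi\div_y(gv_p)&=\Theta_p.\label{wp}
\end{align}
Here $F_p$ and $\Theta_p$ are profiles determined by the terms of index less than $p$, and
\begin{equation}\label{first}
F_0=0,\qquad\Theta_0=0,\qquad\overline{\Theta_1}=-2K\big(\PP(\phi\,\partial_3\overline{gw_0}\,e_3)\big)^3.
\end{equation}
To have $r(0)=a+d$, we take all initial values to be zero except
$$v_0(0)=a^h+K^{-2}\beta\cos y_2\,e_1,\qquad w_1(0)=a^3,\qquad v_2(0)=K^{-2}\sin y_2\,(\partial_2\beta,-\partial_1\beta).$$

\noindent$\bullet$~\textbf{Solution of the profile equations.}
The coupling term in \eqref{vp} does not depend on $y$, so a heat equation determines $v_p^*$. Let $\widetilde w_p$ solve \eqref{wp} with $v_p^*$ in place of $v_p$, and with initial value $w_p(0)$. We define $\overline{v_p}$ by integrating in $s$ the mean of \eqref{vp}, with $\widetilde w_p$ in place of $w_p$. Finally we set
$$w_p\bydef\widetilde w_p-K\phi\Big(\int_0^s\overline{v_p}\,ds'\Big)\cdot\nabla_yg.$$
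Equation \eqref{wp} holds because $\nabla_yg$ solves the heat equation. Equation \eqref{vp} holds because $\overline{g\nabla_yg}=0$, so that $\overline{gw_p}=\overline{g\widetilde w_p}$. This constructs all the profiles.

For $p=0$ we find $v_0^*=K^{-2}\beta e^{-s}\cos y_2\,e_1$ and $\widetilde w_0=K^{-1}\phi\beta\,\gamma(s,y)$, where $\gamma(0)=0$ and
\begin{align*}
(\partial_s-\Delta_y)\gamma&=-e^{-s}\cos y_2\,\partial_{y_1}g\\
&=\tfrac12e^{-2s}\big(\sin(y_1+y_2)+\sin(y_1-y_2)\big)-\tfrac12e^{-3s}\big(\cos y_1+\cos(y_1+2y_2)\big).
\end{align*}
The coefficients of $\cos y_1$ and $\sin(y_1+y_2)$ in $\gamma$ are $\frac14(e^{-3s}-e^{-s})$ and $\frac s2e^{-2s}$. Therefore
$$\int_0^\infty\overline{g\gamma}\,ds=\int_0^\infty\Big(\frac{e^{-4s}-e^{-2s}}8+\frac s4e^{-4s}\Big)ds=-\frac1{64}.$$
The means of \eqref{vp} and \eqref{wp}, together with \eqref{first}, give
$$\overline{w_0}=0,\qquad\partial_s(\overline{v_0},\overline{w_1})=-2\,\overline{g\gamma}\;\PP(\phi^2\partial_3\beta\,e_3),\qquad(\overline{v_0},\overline{w_1})(0)=a.$$
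Let $r_a$ be a truncation of the series whose residual $E$ in \eqref{eqr} satisfies \eqref{res} with $N=m+1$. Then $r_a(0)=a+d$. The other means contribute $O(\lambda^{-1/2}s_\lambda^C)$ to $r_a$, so \eqref{dead} gives
\begin{equation}\label{lim}
r_a(t_\lambda)\longrightarrow a+\tfrac1{32}\PP(\phi^2\partial_3\beta\,e_3)\quad\text{in }H^m.
\end{equation}
The spectra of $r_a$ and $E$ lie in $\{|\xi|\leq C\lambda,\ |\xi_3|\leq C\}$. That of $B$ lies in $\{\lambda/\sqrt2\leq|\xi_h|\leq2\lambda\}$. Moreover
\begin{equation}\label{wiener}
\|\widehat B(t)\|_{L^1(\R^2)}\leq C\lambda^{\frac32}e^{-s/2},\qquad\norm{\widehat{r_a}(t)}_{L^1(\R^3)}\leq C\lambda^{\frac12}e^{-s/2}+Cs_\lambda^C.
\end{equation}

\noindent$\bullet$~\textbf{Estimate of the remainder.}
We must solve, with $R(0)=0$,
\begin{equation}\label{eqR}
\partial_tR-\Delta_\nu R+\PP\div\big(B(R\otimes e_3+e_3\otimes R)+r_a\otimes R+R\otimes r_a+R\otimes R\big)=-E.
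\end{equation}
We work with the Friedrichs approximations, obtained by restricting \eqref{eqR} to a ball in Fourier space. The estimates below do not depend on the ball. Set
$$\widetilde R=(R^h,\lambda^{-\frac12}R^3),\qquad\mu(t,\xi)=(1+|\xi|/\lambda)^me^{\tau(t)(1+|\xi_3|)},$$
where the decreasing function $\tau\geq0$ will be chosen shortly, and
$$X=\|\mu\,\mathcal F\widetilde R\|_{L^2},\qquad X_v=\|(1+|\xi_3|)^{\frac12}\mu\,\mathcal F\widetilde R\|_{L^2},\qquad X_h=\||\xi_h|\,\mu\,\mathcal F\widetilde R\|_{L^2}.$$
The weighted energy estimate reads
$$\frac12\frac d{dt}X^2+|\tau'|X_v^2+X_h^2\leq I_1+I_2+I_3+\|\mu\widehat E\|_{L^2}X,$$
where $I_1$, $I_2$ and $I_3$ come from the terms containing $B$, $r_a$ and $R\otimes R$.

The Fourier transform of the term containing $B$ is
$$\mathcal N=i\xi_3\PP(\xi)\widehat{BR}+i(\xi\cdot\widehat{BR})\,\PP(\xi)e_3.$$
The horizontal part of $\PP(\xi)e_3$ is $-\xi_h\xi_3/|\xi|^2$. Hence
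$$|\mathcal N^h|\leq2|\xi_3||\widehat{BR}|,\qquad|\mathcal N^3|\leq2|\xi_3||\widehat{BR}|+|\xi_h||\widehat{BR^h}|.$$
The only term with a factor $|\xi_h|$ involves $R^h$ and occurs in the equation for $R^3$, so it gains $\lambda^{-\frac12}$ in the equation for $\widetilde R$. For the other terms we use $|\widehat R|\leq\lambda^{\frac12}|\mathcal F\widetilde R|$. Multiplication by $B$ does not shift $\xi_3$, and shifts $\xi_h$ by at most $2\lambda$. By \eqref{wiener} and Young's inequality,
$$I_1\leq C_1\lambda^2e^{-s/2}X_v^2+C_1\lambda e^{-s/2}XX_h,$$
with $C_1$ independent of $\tau$. We now choose
$$\tau(t)=\int_t^{t_\lambda}\big(C_1\lambda^2e^{-\lambda^2t'/2}+\lambda^{\frac32}\big)dt',$$
so that $\tau\leq2C_1+1$ for large $\lambda$. Then $\|\mu\widehat E\|_{L^2}\leq C\lambda^{-m-1}$.

A shift by a point of the spectrum of $r_a$ changes $\mu$ and $1+|\xi_3|$ by bounded factors. Since $|\kappa(\xi)|\leq|\xi_h|+|\xi_3|$, we get
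$$I_2\leq C\lambda^{\frac12}\norm{\widehat{r_a}}_{L^1}(X_v^2+XX_h)\leq C\big(\lambda e^{-s/2}+\lambda^{\frac12}s_\lambda^C\big)(X_v^2+XX_h).$$
For $I_3$, the Cauchy-Schwarz inequality gives $\|e^{\tau(1+|\xi_3|)}f\|_{L^1}\leq C\lambda^{\frac32}\norm{\mu f}_{L^2}$. It follows that $\norm{\mu(f_1*f_2)}_{L^2}\leq C\lambda^{\frac32}\norm{\mu f_1}_{L^2}\norm{\mu f_2}_{L^2}$. As $(1+|\xi_3|)^{\frac12}$ is subadditive,
$$I_3\leq C\lambda^{\frac52}X\,(X_v^2+XX_h).$$

As long as $X\leq\lambda^{-2}$, the total coefficient of $X_v^2$ on the right is at most $C_1\lambda^2e^{-s/2}+C\lambda\leq|\tau'|$. Absorbing $X_h$ as well, we obtain
$$\frac d{dt}X^2\leq C\big(\lambda^2e^{-\lambda^2t}+\lambda s_\lambda^C\big)X^2+C\lambda^{-m-1}X.$$
The coefficient of $X^2$ has a bounded integral over $[0,t_\lambda]$. Thus $X\leq C\lambda^{-m-1}$, and by continuity this holds on the whole interval. Consequently
\begin{equation}\label{Rsmall}
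\sup_{[0,t_\lambda]}\norm R_{H^m}\leq C\lambda^{m+\frac12}\sup_{[0,t_\lambda]}X\leq C\lambda^{-\frac12}.
\end{equation}

For fixed $\lambda$, the time derivatives of the Friedrichs approximations are bounded in $H^{m-2}$. A subsequence therefore converges locally to a solution of \eqref{eqR} which satisfies \eqref{Rsmall}. Then $r=r_a+R$ solves \eqref{eqr}. Its divergence solves $(\partial_t-\Delta_\nu)\div r=0$ with zero datum, so it vanishes. Since $r$ is bounded in $H^3$ and all derivatives of $B$ are bounded, the usual $H^k$ energy estimates propagate the $H^\infty$ regularity of $r(0)$. The proposition follows from \eqref{lim} and \eqref{Rsmall}.
\end{proof}

\subsection{Generation of an arbitrary field}

\begin{prop}\label{pol}
Let $a\in\cE_\sigma$, $W\in H^\infty_\sigma$, $m\geq3$ and $\eta>0$. There are $f\in\cE$ and $t_1\in(0,\eta)$ such that $t_1<T^*(a+\PP(fe_3))$ and
$$\norm{S(t_1)\big(a+\PP(fe_3)\big)-W}_{H^m}<\eta.$$
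\end{prop}

\begin{proof}
\noindent$\bullet$~\textbf{The case $W=a+Z$, with $Z$ as in \eqref{elem}.}
Write $\zeta=(c\,\omega,\zeta^3)$, where $\omega$ is a unit vector of $\R^2$. Put $k_0=(\omega,-c/\zeta^3)$, $\Lambda=\Z k_0$, $\theta=k_0\cdot y$ and $\sigma=1+\nu(c/\zeta^3)^2$. The vectors $k_0$ and $\zeta$ form an orthogonal basis of a plane containing $e_3$. Hence $\PP(k_0)e_3=\zeta^3\zeta$. Define
$$f\bydef-\frac{2\sqrt\sigma}{\lambda|k_0|^2\zeta^3}\,\Delta\big(\alpha\cos(\lambda k_0\cdot x)\big)\in\cE.$$
Since $\Delta\PP$ is a differential operator of order two,
$$\PP(fe_3)=(\lambda A_0+A_1+\lambda^{-1}A_2)(x,\lambda x),\qquad A_0=2\sqrt\sigma\,\alpha\cos\theta\;\zeta,\qquad\overline{A_p}=0.$$

We solve \eqref{formal} with $U\sim\sum_{p\geq0}\lambda^{1-p}U_p$. The initial values of $U_0$, $U_1$, $U_2$ are $A_0$, $a+A_1$, $A_2$, and the others are zero. Let $U_0=e^{-\sigma s}A_0$. As $k_0\cdot U_0=0$, every vector profile $U'$ satisfies
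$$Q_0(U_0\otimes U'+U'\otimes U_0)=\partial_\theta\big((k_0\cdot U')U_0\big).$$
In particular $U_0$ solves the leading equation. For $p\geq1$ the equation is
$$(\partial_s-L_0)U_p+\partial_\theta\big((k_0\cdot U_p)U_0\big)=F_p,$$
where the profile $F_p$ depends on $U_0,\dots,U_{p-1}$. The scalar product with $k_0$ is a heat equation, which determines $k_0\cdot U_p$. A second heat equation then determines the profile $U_p$. For $p=1$, the mean of the equation is
$$\partial_s\overline{U_1}=-\PP\div\overline{U_0\otimes U_0}=2\sigma e^{-2\sigma s}Z,\qquad\text{so that}\quad\overline{U_1}=a+(1-e^{-2\sigma s})Z.$$

Let $v$ be a truncation of high order of $\sum\lambda^{1-p}U_p^\sharp$. Then $v(0)=a+\PP(fe_3)$, and $v(t_\lambda)\to a+Z$ in $H^m$ by \eqref{dead}. The field $(I-\PP)v$ vanishes at $t=0$ and solves $(\partial_t-\Delta_\nu)(I-\PP)v=(I-\PP)\cR(v)$. By \eqref{res}, it can be made smaller than any given power of $\lambda^{-1}$ in $H^{m+3}$. We may therefore replace $v$ by $\PP v$, and assume that $\div v=0$ and $\norm{\cR(v)}_{H^m}\leq C\lambda^{-m-1}$ on $[0,t_\lambda]$.

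The rescaled field $v_{1/\lambda}$ satisfies on $[0,s_\lambda]$
$$\norm{\nabla v_{1/\lambda}(s)}_{C^m}\leq Ce^{-s}+C\lambda^{-1}s_\lambda^C,\qquad\norm{\cR(v_{1/\lambda})}_{L^1H^m}\leq C\lambda^{-m-\frac12}.$$
We apply Lemma \ref{stab}(a) to it and scale back. The solution $S(t)v(0)$ exists on $[0,t_\lambda]$ and stays within $C\lambda^{-1}$ of $v(t)$ in $H^m$. We take $t_1=t_\lambda$ with $\lambda$ large.

\medskip
\noindent$\bullet$~\textbf{The general case.}
By Lemma \ref{cone}, we may assume that $W=a+Z_1+\dots+Z_n$ with elementary $Z_j$. We argue by induction on $n$. The induction hypothesis, applied with $a+Z_1$ in place of $a$, gives $f'\in\cE$ and $t'<\eta/2$ such that
$$\norm{S(t')\big(a+Z_1+\PP(f'e_3)\big)-W}_{H^m}<\eta/2.$$
We apply the first case to $a+\PP(f'e_3)\in\cE_\sigma$ and $Z_1$. It gives $f''\in\cE$ and $t''<\eta/2$ such that $S(t'')\big(a+\PP((f'+f'')e_3)\big)$ is as close as we wish in $H^m$ to $a+Z_1+\PP(f'e_3)$. By Lemma \ref{stab}(a), we can take $f=f'+f''$ and $t_1=t'+t''$.
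\end{proof}

\section{Proof of the main Theorems}

\subsection{Proof of Theorem \ref{th2} and Corollary \ref{cor}}\label{sec41}

Since $m$ is arbitrary, we take $m\geq3$ and prove Theorem \ref{th2} with $C^{m-2}$ in place of $C^m$. The $H^m$ norm controls both this norm and the $\cB_1$ norm.

\medskip
\noindent$\bullet$~\textbf{Choice of the parameters.}
Let $\eta>0$ be small in terms of $W$, $T$, $m$ and $\eps$. Take $a'\in\cE_\sigma$ with $\norm{a'-a}_{H^m}<\eta$. Proposition \ref{pol} gives $a''=a'+\PP(fe_3)$ and $t_1<\eta$ such that
$$\norm{S(t_1)a''-W}_{H^m}<\eta.$$
Next let $\eta'>0$ be small in terms of $a''$, $t_1$ and $\eta$. The space $\partial_3\cE$ is dense in $H^m$. Taking $\phi=\phi_0(\cdot/L)$ with $\phi_0(0)=1$ and $L$ large, we can thus choose $\beta$ and $\phi$ such that
$$\norm{\tfrac1{32}\phi^2\partial_3\beta-f}_{H^m}<\eta'.$$
The field $d$ in \eqref{Bd} oscillates only in $x_2$. By \eqref{basic}, $\norm d_{\cB_1}\leq CK^{-2}\norm\beta_{H^2}$ for all $\lambda\geq1$. We fix $K$ so that this is less than $\eta$. Let $r$ be given by Proposition \ref{jets}, with $r(0)=a'+d$.

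Two parameters remain, $\lambda$ and the index $n$ of Lemma \ref{cut}. We take $\lambda$ large, and then $n$ large in terms of $\lambda$.

\medskip
\noindent$\bullet$~\textbf{Cutting off the jets.}
As $\widehat B$ vanishes near the origin, we can define a field of $H^\infty_\sigma$ by
\begin{equation}\label{V}
V\bydef\big(-\chi_n'\nabla_h\Delta_h^{-1}B,\ \chi_nB\big)=\curl\Psi,\qquad\Psi\bydef\chi_n\,(-\partial_2,\partial_1,0)\Delta_h^{-1}B.
\end{equation}
Every term of $\cR(V)=-\nu\partial_3^2V+\PP(V\cdot\nabla V)$ contains a derivative of $\chi_n$ and decays exponentially in time. Hence, for fixed $\lambda$,
\begin{equation}\label{V1}
\norm{\cR(V)}_{L^1(\R_+;H^m)}+[V(0)]_q+\|V^h(0)\|_{\cB_1}\longrightarrow0\qquad\text{as }n\to\infty.
\end{equation}
This is where we use $q>1$. Lemma \ref{cut} also gives, with $C$ independent of $n$ and $\lambda$,
\begin{equation}\label{V2}
\norm{V(t)}_{C^{m+1}}+[V(t)]_1\leq C\lambda^{m+3}e^{-\lambda^2t/2}.
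\end{equation}
The supremum and the integral of the right-hand side over $[t_\lambda,\infty)$ tend to zero as $\lambda\to\infty$. We set
$$b=a'-a+d+V(0),\qquad u(t)=S(t)(a+b),\qquad t_0=t_\lambda+t_1.$$
Then $[b]_q+\|b^h\|_{\cB_1}\leq C\eta$ and $t_0<2\eta$.

\medskip
\noindent$\bullet$~\textbf{The interval $[0,t_\lambda]$.}
We have $u(0)=V(0)+r(0)$ and, by \eqref{eqr},
$$\cR(V+r)=\cR(V)+\PP\div\big((V-Be_3)\otimes r+r\otimes(V-Be_3)\big).$$
For fixed $\lambda$, the derivatives of $V-Be_3$ are bounded uniformly in $n$, and vanish for $|x_3|<2^n$. By \eqref{V1} and dominated convergence, $\cR(V+r)\to0$ in $L^1(0,t_\lambda;H^m)$ as $n\to\infty$. Lemma \ref{stab}(a) and Proposition \ref{jets} show that $u$ exists on $[0,t_\lambda]$ and that
$$\norm{u(t_\lambda)-V(t_\lambda)-a''}_{H^m}<2\eta'.$$

\medskip
\noindent$\bullet$~\textbf{Later times.}
If $Y$ is a smooth solution of \eqref{NS}, then
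$$\norm{\cR(V+Y)}_{H^m}\leq\norm{\cR(V)}_{H^m}+C\norm V_{C^{m+1}}\norm Y_{H^{m+1}}.$$
By \eqref{V1} and \eqref{V2}, we can apply Lemma \ref{stab}(a) to $v=V+Y$ after the time $t_\lambda$. We do so first on $[t_\lambda,t_0]$, with $Y(t)=S(t-t_\lambda)a''$. By the choice of $\eta'$, this gives
\begin{equation}\label{t0}
\norm{u(t_0)-V(t_0)-W}_{H^m}<2\eta.
\end{equation}
We do so again with $Y(t)=S(t-t_0)W$, and obtain
$$\norm{u(t)-V(t)-S(t-t_0)W}_{H^m}\leq C(W,T,m)\,\eta\qquad\text{for }t_0\leq t\leq t_0+T.$$
If $W=0$, then $Y=0$ and this last step is valid on $[t_0,\infty)$. In view of \eqref{V2}, the estimates of the theorem follow.

Finally, the three applications of Lemma \ref{stab} remain valid if $b$ is replaced by a field which is sufficiently close to it in $H^m$. We may therefore take $b\in\cV$. This proves Theorem \ref{th2}.\qed

\medskip
Part (i) of Corollary \ref{cor} is the case $W=0$, $q=2$. For part (ii), note that for dyadic $\ell$
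\begin{equation}\label{scale}
\norm{\ell^{-1}b(\cdot/\ell)}_{\cB_q}=\ell^{\frac12}\norm b_{L^2}+[b]_q.
\end{equation}
Under the assumption of (ii), it follows by scaling that every $b\in\cV$ with $[b]_2$ small generates a global smooth solution. We apply Theorem \ref{th2} with $a=0$ and $T=0$. Then $u(t_0)$ generates a global smooth solution and is as close as we wish to $W$.\qed

\subsection{Proof of Theorem \ref{th1}}

\noindent$\bullet$~\textbf{The set $\mathcal G$.}
Let $\mathcal X$ be the Banach space of divergence free fields of $\cB_q$. Its subspace $H^\infty_\sigma$ is dense. Fix $W\in H^\infty_\sigma$, $0<T'<T^*(W)$ and an integer $i\geq1$. Consider the set of $u_0\in\mathcal X$ for which there are a dyadic $\ell<1/i$ and $t_0>0$, with $\ell^2(t_0+T')<1/i$, such that
\begin{equation}\label{O}
\sup_{0\leq t\leq T'}\norm{u_\ell(t_0+t)-S(t)W}_{L^2(|x|<i)}<\frac1i
\end{equation}
for every Leray solution on $[0,1/i]$ with initial velocity $u_0$ and $\norm\rho_{L^\infty L^2}\leq i$. Let $\mathcal O(W,T',i)$ be the interior of this set. We claim that it is dense in $\mathcal X$.

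Let $a\in H^\infty_\sigma$ and $\eps>0$. Theorem \ref{th2}, applied to the pair $(0,W)$, gives $b\in\cV$ with $[b]_q<\eps$ and $t_0>0$ such that $U(t)=S(t)b$ satisfies
$$\sup_{0\leq t\leq T'}\norm{U(t_0+t)-S(t)W}_{L^2(|x|<i)}<\frac1{2i}.$$
Put $u_0^\ell=a+\ell^{-1}b(\cdot/\ell)$. By \eqref{scale}, $\|u_0^\ell-a\|_{\cB_q}<2\eps$ for small dyadic $\ell$.

Let $Y(t)=S(t)a$. For small $\ell$, the rescaled solution $Y_\ell$ exists on $[0,t_0+T']$ and $\norm{Y_\ell}_{C^1}\leq C\ell$ there. Hence $\norm{\cR(Y_\ell+U)}_{L^2}\leq C\ell$. If $(u,\rho)$ is a Leray solution as above, then $u_\ell$ is the velocity of a Leray solution whose density $\ell^3\rho(\ell^2t,\ell x)$ has $L^2$ norm at most $i\ell^{\frac32}$. Lemma \ref{stab}(b) gives
$$\sup_{[0,t_0+T']}\norm{u_\ell-Y_\ell-U}_{L^2}\leq C\big(\ell^{-\frac12}\|u_0-u_0^\ell\|_{L^2}+\ell+i\ell^{\frac32}\big),$$
with $C$ independent of $\ell$ and of $(u,\rho)$. Also $\norm{Y_\ell}_{L^2(|x|<i)}\leq C\ell$. If we fix $\ell$ small enough, \eqref{O} therefore holds for all $u_0$ in a neighbourhood of $u_0^\ell$. This proves the claim.

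We define $\mathcal G$ as the intersection of the sets $\mathcal O(W,T',i)$, where $W$ runs over a countable dense subset of $H^\infty_\sigma$, $T'\in(0,T^*(W))$ is rational and $i\geq1$. By Baire's theorem, $\mathcal G$ is a dense $G_\delta$ subset of $\mathcal X$.

\medskip
\noindent$\bullet$~\textbf{Proof of (ii).}
For $(W,T')$ in the countable family, we let $i\to\infty$ in \eqref{O}, with $t_i=\ell^2t_0$. By Lemma \ref{stab}(a), every smooth solution on a compact interval is a uniform limit in $H^3$ of solutions from this family. A diagonal argument gives (ii).

\medskip
\noindent$\bullet$~\textbf{Proof of (i).}
Suppose that a weak solution satisfies one of the conditions in \eqref{class}. It is a Leray solution by Lemma \ref{ee}, so (ii) applies to it. The double integral in \eqref{basic} is the square of the $L^2$ norm of a difference quotient. These quotients pass to the limit in the sense of distributions on $\{z\neq0\}$, so we can use weak lower semicontinuity.

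If $u\in L^\infty_TH^{0,\frac12}$, scale invariance gives
$$[W]_2\leq\sup_{0\leq t\leq T'}[S(t)W]_2\leq C\norm u_{L^\infty_TH^{0,1/2}}\qquad\text{for every }W\in H^\infty_\sigma,$$
with an absolute constant $C$. This is impossible. If $\nabla_hu\in L^2_TH^{0,\frac12}$, we get in the same way
$$\int_0^{T'}[\nabla_hS(t)W]_2^2\,dt\leq C\liminf_{i\to\infty}\int_{t_i}^{t_i+\ell_i^2T'}[\nabla_hu]_2^2\,dt=0,$$
which is false for $W\neq0$. This proves Theorem \ref{th1}.\qed

\appendix
\section{Appendix}

Here $\nu=1$, and we show that data which are small in $H^{0,\frac12}$ can lead to a singularity under a small smooth force. We rely on the following statement from the preprint \cite[Theorem 1.1]{OAI}; see also \cite{LR}. It is not used elsewhere in the paper.

\begin{quote}
There exist $F\in C_c^\infty((0,\infty)\times\R^3)$ and a smooth solution $U$ of the Navier-Stokes equations on $[0,1)\times\R^3$ with force $F$, such that $U(0)=0$, the support of $U(t)$ lies in a fixed compact set $\mathcal K$, and $\limsup_{t\to1}\norm{U(t)}_{L^\infty}=\infty$.
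\end{quote}

\begin{theo}[\textbf{Blow-up from small data with a small force}]
For every $\eps>0$ there are $T>0$, $u_0\in\cV$ and $\widetilde F\in C^\infty([0,T];H^\infty_\sigma)$ with
$$\norm{u_0}_{H^{0,1/2}}+\|\widetilde F\|_{L^1_TH^{1/2}}<\eps,$$
such that the solution of $(NS_1)$ with datum $u_0$ and force $\widetilde F$ is smooth on $[0,T)$ and unbounded as $t\to T$.
\end{theo}

The force is measured in the isotropic norm. If the datum were also small in $H^{\frac12}$, the solution would remain smooth by the Fujita-Kato theory.

\begin{proof}
Let $\eta>0$, and choose $\delta\in(0,1)$ such that $\norm F_{L^1(1-\delta,1;H^3)}<\eta$. We run the construction of subsection \ref{sec41} up to the time $t_0$, with $a=0$, $W=U(1-\delta)$, $m=3$ and $q=2$. It gives an unforced solution $u$, with $u(0)\in\cV$ and $[u(0)]_2\leq C\eta$, which satisfies \eqref{t0}.

Let $\psi\in C_c^\infty(\R^3)$ be equal to $1$ near $\mathcal K$, and set $V'=V-\curl(\psi\Psi)$, with $\Psi$ as in \eqref{V}. Each space-time derivative of $\Psi$ is $O(\lambda^Ce^{-\lambda^2t/2})$, uniformly in $n$. By \eqref{V1} and \eqref{V2}, we can therefore choose $\lambda$ and $n$ so that in addition
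$$\norm{V'(t_0)-V(t_0)}_{H^3}+\norm{\cR(V')}_{L^1(t_0,\infty;H^3)}<\eta.$$
For $t_0\leq t<t_0+\delta$, put $\widetilde u(t)=V'(t)+U(1-\delta+t-t_0)$. The two terms have disjoint supports, so
$$\cR(\widetilde u)(t)=\cR(V')(t)+\PP F(1-\delta+t-t_0).$$
Moreover $\norm{\widetilde u(t_0)-u(t_0)}_{H^3}<3\eta$.

Let $\vartheta(t)$ increase smoothly from $0$ to $1$ on an interval $[t_0,t_0+\delta']$ on which both $u$ and $\widetilde u$ are smooth. Set $v=(1-\vartheta)u+\vartheta\widetilde u$. On this interval $\cR(v)-\vartheta'(\widetilde u-u)$ is bounded in $H^3$, uniformly as $\delta'\to0$. For small $\delta'$ we thus have
$$\norm{\cR(v)}_{L^1(0,t_0+\delta;H^3)}\leq6\eta.$$
The force $\cR(v)$ is smooth up to the time $t_0+\delta$, at which $v$ becomes unbounded.

It remains to replace $v$ by $v_{1/\ell}$, with $\ell$ dyadic and small. This preserves $[v(0)]_2$ and the $L^1\dot H^{\frac12}$ norm of the force. It multiplies the $L^2$ norm of the datum and the $L^1L^2$ norm of the force by $\ell^{\frac12}$. Taking $\eta$ small gives the result.
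\end{proof}

\end{document}
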